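\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\stat}[2]{\bigskip\noindent #1 .- {\itshape #2}\bigskip}
\newcommand{\pf}{\noindent Proof .- }
\newcommand{\fin}{\hfill$\Box$\bigskip}

\begin{document}

\title{A spectral inequality for planar operators\\ with measurable coefficients and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Abstract .- We prove a spectral inequality for uniformly elliptic operators in two
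dimensions whose coefficients are only bounded and measurable. It implies that the
associated heat equation is null controllable in any time from any open set, at a cost
which depends on the coefficients only through their ellipticity bounds. This was known
in dimension one and is false in dimension three.

\bigskip

R\'esum\'e .- On d\'emontre une in\'egalit\'e spectrale pour les op\'erateurs
uniform\'ement elliptiques du plan \`a coefficients mesurables born\'es. On en d\'eduit la
contr\^olabilit\'e \`a z\'ero de l'\'equation de la chaleur associ\'ee, en tout temps et
depuis tout ouvert.

\section{Introduction and main results}

This article deals with sums of eigenfunctions of planar elliptic operators whose
coefficients have no regularity. Let $\Omega\subset\mathbb{R}^2$ be a bounded connected
Lipschitz domain. Let $A(x)$ be a real symmetric matrix and $\varrho(x)$ a real function,
both measurable, such that for some $\Upsilon\geq1$
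\begin{equation}\label{ell}
\Upsilon^{-1}I\leq A\leq\Upsilon I,\qquad \Upsilon^{-1}\leq\varrho\leq\Upsilon .
\end{equation}
We consider
\[
\PP=-\varrho^{-1}\dv(A\nabla\,\cdot\,)\quad\text{in }L^2(\Omega,\varrho\,dx),
\]
with Dirichlet or Neumann conditions. This operator is self-adjoint and has an orthonormal
basis of eigenfunctions $\Phi_j$, with eigenvalues
$0\leq\lambda_1\leq\lambda_2\leq\dots\to\infty$. We write $\mathcal{X}_\Lambda$ for the span of the
$\Phi_j$ with $\lambda_j\leq\Lambda$. Throughout, $\omega$ is a nonempty open subset of $\Omega$.

\stat{Theorem 1.1}{There are $C,\beta>0$, depending only on $(\Omega,\omega,\Upsilon)$, such that
for all $\Lambda\geq2$ and all numbers $a_j$,
\begin{equation}\label{spec1}
\sum_{\lambda_j\leq\Lambda}|a_j|^2\leq Ce^{C\Lambda/(\ln\Lambda)^{\beta}}
\int_\omega\Big|\sum_{\lambda_j\leq\Lambda}a_j\Phi_j\Big|^2,
\end{equation}
and, with $\tau=(\ln\Lambda)^{-1-\beta}$,
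\begin{equation}\label{spec2}
\sum_{\lambda_j\leq\Lambda}|a_j|^2\leq Ce^{C\Lambda/(\ln\Lambda)^{1+\beta}}
\int_0^{\tau}\!\!\int_\omega\Big|\sum_{\lambda_j\leq\Lambda}a_je^{-\lambda_jt}\Phi_j\Big|^2 .
\end{equation}}

For smooth coefficients, \eqref{spec1} holds with the factor $e^{C\sqrt\Lambda}$ (see \cite{LR},
\cite{LZ}, \cite{JL}). Buffe and Phung \cite{BP} obtained a spectral inequality for the
degenerate operators $-\partial_x(x^a\partial_x)$, $0<a<2$. These proofs add one variable and
apply a Carleman estimate to $-\partial_s^2+\PP$. For measurable coefficients on an interval,
Alessandrini and Escauriaza \cite{AE} replaced the Carleman estimate by quasiconformal
mappings. In our case $-\partial_s^2+\PP$ acts in three variables and neither tool is
available, so we do not add a variable.

We do not claim that the rates in Theorem 1.1 are optimal. What matters is that the power
of the logarithm in \eqref{spec2} exceeds one, because the Lebeau-Robbiano iteration then
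takes a finite time (compare \cite{DM}). This gives our main application.

\stat{Theorem 1.2}{For every $T>0$ and $y^0\in L^2(\Omega)$ there is
$f\in L^2(\omega\times(0,T))$ such that the solution of
\[
\varrho\,\partial_ty-\dv(A\nabla y)=1_\omega f\quad\text{in }\Omega\times(0,T),\qquad y_{|t=0}=y^0,
\]
with Dirichlet or Neumann conditions, satisfies $y(\cdot,T)=0$. For $T\leq1$ one can take
$\|f\|\leq\exp\exp(CT^{-1/\beta})\|y^0\|$, with $C,\beta$ depending only on
$(\Omega,\omega,\Upsilon)$.}

Since no regularity is needed, some degenerate equations follow by a change of variables.

\stat{Theorem 1.3}{Let $\Omega$ be the unit disc, let $0<a<2$, and let $A$ satisfy \eqref{ell}.
The Dirichlet problem for $\partial_ty-|x|^a\dv(A\nabla y)=1_\omega f$ is null controllable in
$L^2(\Omega,|x|^{-a}dx)$ in every time $T>0$.}

The control of heat equations with rough coefficients is an old question (see \cite{FCZ},
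\cite{Zu}). In dimension one it was settled in \cite{AE}; see \cite{BT} for a recent use in
homogenization. In dimension three and higher the answer is negative, since H\"older
continuous coefficients allow compactly supported eigenfunctions \cite{Fi}. Positive
results in several dimensions concern Lipschitz leading coefficients (see \cite{FI},
\cite{BM}, \cite{LBT}) or jumps across smooth interfaces (see \cite{DOP}, \cite{LRR}). To our
knowledge the planar case was open.

Let us describe the proof. The functions $(\PP-\lambda)^ju$ solve a weakly coupled elliptic
system, and we prove a propagation of smallness for such systems (Theorem 2.1). Planar
methods apply to a single real equation, so we take a Gaussian combination of the
components. After a small correction it solves a scalar equation outside a finite set of
poles, and probability bounds the number of poles. This alone gives \eqref{spec2} with
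$\beta=0$, which just fails to imply Theorem 1.2. The gain comes from homogenization: at most
scales any measurable $A$ behaves like a constant matrix, and at those scales most poles
can be avoided.

Several ideas are borrowed. Quasiconformal changes of variables and punctured nodal
domains were used for one real equation in \cite{NPS}, \cite{LMNN}, \cite{LBS}. The function
$h$ of Lemma 2.5 is related to the one of Dong \cite{Do}. Lemma 2.7 is a quantitative relative
of the results of \cite{APR}. The matrices $\bar A_\Sigma$ below are the subadditive quantities
of \cite{AKM}. Repeated Gaussian filtering in the time frequency comes from \cite{Ta},
\cite{LL}.

Section 2 states the inequality for systems, deduces Theorem 1.1 from it, and then proves
it. Section 3 contains the proofs of Theorems 1.2 and 1.3.

\section{Key inequalities}

\subsection{Notation and classical tools}

Except in Section 2.3, $A$ and $\varrho$ are smooth on $\mathbb{R}^2$ and satisfy \eqref{ell}. No
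constant depends on their derivatives. We put $L=\dv(A\nabla\,\cdot\,)$ and
$\nabla^\perp=(\partial_2,-\partial_1)$. The mean of $f$ on $S$ is $\av{f}{S}$, and
$\|f\|_{p,S}=\av{|f|^p}{S}^{1/p}$. The total variation of a measure is $\|\mu\|$. We write
$f_\sigma$ for the convolution of $f$ with a radial mollifier of radius $\sigma$, and
$a\approx b$ for $ca\leq b\leq Ca$. We use the following facts.

\medskip
(T1) The estimates of Caccioppoli and De Giorgi-Nash-Moser hold with right-hand sides in
$L^q+\dv L^\infty$, $q>1$. The Harnack inequality and the maximum principle hold for
$Lv=Vv$ on a disc of radius $s$ when $s^2\|V\|_\infty$ is small (see \cite{GT}).

\medskip
(T2) Given a real function $u$, there is a measurable, symmetric, uniformly elliptic
$\tilde A$ with $\det\tilde A=1$ and $\tilde A\nabla u=A\nabla u$. Indeed, in an orthonormal basis
whose first vector is parallel to $\nabla u$, it suffices to change the entry $a_{22}$. Put
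$\tilde L=\dv(\tilde A\nabla\,\cdot\,)$, so that $\tilde Lu=Lu$. There is a quasiconformal
homeomorphism $z=\Psi(x)$ of the plane, fixing $0$ and $1$, which carries the Dirichlet form of
$\tilde L$ to that of $\Delta$. Discs are denoted by $B(x,s)$, $B_s=B(0,s)$ in the $x$-plane and by
$D(z,t)$ in the $z$-plane. The image of $B(x,s)$ lies between two discs of center $\Psi(x)$ and
comparable radii. For discs $B'\subset B$ of radii $s',s$ and sets $S\subset B$,
\[
c\Big(\frac{s'}{s}\Big)^{1/\alpha}\leq\frac{\diam\Psi(B')}{\diam\Psi(B)}\leq C\Big(\frac{s'}{s}\Big)^{\alpha},
\qquad \frac{|\Psi(S)|}{|\Psi(B)|}\leq C\Big(\frac{|S|}{|B|}\Big)^\alpha .
\]
The Jacobian of $\Psi$ satisfies a reverse H\"older inequality with an exponent $q\in(1,2)$.
The same holds for $\Psi^{-1}$, and all constants depend only on $\Upsilon$ (see \cite{AIM}). We take
$\alpha\leq1/8$ smaller than the H\"older exponent in (T1), and put $q'=q/(q-1)$.

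\medskip
(T3) Let $Z$ be closed with at least two points, let $\dd=\dist(\cdot,Z)$, and let $\rho$ be the
density of the hyperbolic metric of the components of $\mathbb{C}\setminus Z$. If $z_1\in Z$ is
nearest to $z$ and $z_2\in Z\setminus\{z_1\}$, then (see \cite{BPo}, \cite{Os})
\[
\Delta\ln\rho=\rho^2,\qquad|\nabla\ln\rho|\leq\frac{C}{\dd},\qquad
\frac{c}{1+\big|\ln(|z_2-z_1|/\dd(z))\big|}\leq\rho(z)\dd(z)\leq2 .
\]

\medskip
(T4) Let $H$ be a constant plus the logarithmic potential of a compactly supported signed
measure, and let $p<\infty$. There is a function $G$ with $|\{G>t\}|\leq C\|\Delta H\|/t$ such
that, for almost every $z$ and all $t>0$,
\[
\av{|\nabla H-\nabla H(z)|}{D(z,t)}\leq tG(z),\qquad
\|H-H(z)-\nabla H(z)\cdot(\,\cdot-z)\|_{p,D(z,t)}\leq t^2G(z).
\]
This follows from the weak type $(1,1)$ of maximal singular integrals and the
Sobolev-Poincar\'e inequality (see \cite{CZ}, \cite{ABC}). If $H$ is smooth, $G$ can be taken
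lower semicontinuous and the bounds hold for every $z$.

\subsection{Propagation of smallness for systems}

For a dyadic square $\Sigma$ and $i=1,2$, let $w_{\Sigma,i}$ solve $Lw=0$ in $\Sigma$, $w=x_i$ on
$\partial\Sigma$. Define $\bar A_\Sigma$ by $\bar A_\Sigma e_i=\av{A\nabla w_{\Sigma,i}}{\Sigma}$. Then
$\bar A_\Sigma k\cdot k$ is the least mean energy of a function equal to $k\cdot x$ on
$\partial\Sigma$. Hence $\bar A_\Sigma$ is symmetric, satisfies \eqref{ell}, and is at most the mean of
the matrices of the four children of $\Sigma$.

Let $\mathcal{O}=(-N_0,N_0)^2$, where $N_0$ is a large integer. Using the squares of side $2^{-m}$
we obtain functions $\bar A_m$ and $w_{m,i}$ on $\mathcal{O}$. Put
$J_m=\int_{\mathcal{O}}\mathrm{tr}(\bar A_m+\bar A_m^2)$. Expanding the squares gives, for $m\leq m'$,
\begin{equation}\label{J}
\sum_i\int_{\mathcal{O}}|A^{1/2}\nabla(w_{m',i}-w_{m,i})|^2+\int_{\mathcal{O}}|\bar A_{m'}-\bar A_m|^2\leq J_{m'}-J_m .
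\end{equation}
So $J_m$ is nondecreasing, and it is bounded. The \emph{defect} of $A$ at frequency $\kappa$ is
\[
\mathcal{D}(\kappa)=J_{m+l}-J_{m-l},\qquad m=\lfloor\log_2\kappa\rfloor,\quad l=\lfloor\log_2m\rfloor .
\]

\stat{Theorem 2.1}{There are $N_0$ and $\theta\in(0,1)$, depending only on $\Upsilon$, with the
following property. For each $\eps_0\in(0,1)$ there are $\gamma,\beta_*\in(0,1/100)$ and
$C_*,\kappa_0>0$, depending only on $(\Upsilon,\eps_0)$, such that the following holds. Let
$\kappa\geq\kappa_0$, let $\lambda$ be real with $|\lambda|\leq\kappa^{1+\gamma^2}$, and let $\uu$ be a
smooth function with values in a Euclidean space of any dimension, such that
\[
|\uu|\leq1/2,\qquad|L\uu+\lambda\varrho\uu|\leq\kappa|\uu|\qquad\text{in }\mathcal{O}.
\]
Suppose that
\[
\text{(a)}\ \ K=C_*\kappa,\qquad\text{or}\qquad
\text{(b)}\ \ K=\kappa(\ln\kappa)^{-\beta_*}\ \text{ and }\ \mathcal{D}(\kappa)\leq(\ln\kappa)^{-1/4}.
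\]
If $|\uu|\leq e^{-K}$ on a subset of $B_1$ of measure $1$, then $|\uu|\leq e^{-\theta K}$ on $B_4$
outside a set of measure $\eps_0$.}

The proof is in Section 2.4.

\subsection{Inequality for sums of eigenfunctions}

\stat{Corollary 2.1}{There are $\beta,\Lambda_0>0$, depending only on $(\Omega,\omega,\Upsilon)$, such
that for $\Lambda\geq\Lambda_0$, $\tau=(\ln\Lambda)^{-1-\beta}$ and $u\in\mathcal{X}_\Lambda$,
\[
\|u\|_{L^2(\Omega)}\leq e^{\Lambda^{1-\beta}}\sup_{|s|\leq\tau}\|e^{is\PP}u\|_{L^2(\omega)} .
\]}

\pf \textit{Step 1: Reductions.} A bi-Lipschitz map sends $\Omega$ to a smooth domain. Glue two
copies of it along the boundary and extend the eigenfunctions oddly or evenly. These
operations preserve \eqref{ell} with another $\Upsilon$. So we may work on a closed connected
smooth Riemannian surface. Under mollification of $A$ and $\varrho$ the resolvents converge, and
so do the eigenvalues and the spectral subspaces. Our constants will be uniform, so we
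may assume that the coefficients are smooth.

By (T1), $\|v\|_{C^\alpha}\leq C\Lambda\|v\|_{L^2}$ on $\mathcal{X}_\Lambda$. Suppose that
$\|u\|_{L^2}=\Lambda^{-2}$ and that the inequality fails. Then
$|e^{is\PP}u|\leq\exp(-c\Lambda^{1-\beta})$ on a fixed disc $\omega'\Subset\omega$ for $|s|\leq\tau$. We
show that $|u(x_*)|\leq C\Lambda^{-9}$ at every point $x_*$, which is a contradiction.

\textit{Step 2: A chain of discs.} Put $\theta_1=\theta/4$ and $\eps_1=\theta_1^{50/\alpha}$. We use
Theorem 2.1 with $\eps_0=\eps_1^2$, and put $\beta_1=\gamma^2/10$. Let $I_1\approx\ln\Lambda$ be the
largest integer with $\theta_1^{I_1}\geq\Lambda^{-\beta_1}$. Choose discs $B^i=B(x_i,\ell_i)$,
$1\leq i\leq I$, as follows. For $i\leq I_1$ they have radius $C/I_1$, consecutive centers are
at most one radius apart, $B^1\subset\omega'$ and $x_{I_1}=x_*$. After that $x_i=x_*$ and
$\ell_i=\eps_1\ell_{i-1}$, until $\ell_I\leq\Lambda^{-10/\alpha}$. On $B^i$ we use normal
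coordinates, rescaled so that $B^i$ becomes $B_1$. Let $\mathcal{D}_i$ be the corresponding defect.

Let $K_i=\theta_1^{i-1}K_1$, where $K_1$ is a power of $2$ in
$[\Lambda^{1-2\beta_1},\Lambda^{1-\beta_1}]$. Then $K_{I_1}\geq\Lambda^{1-3\beta_1}$ and
$K_{I+1}\geq\Lambda^{1/2}$. Define $\kappa_i'$ by $K_i=\kappa_i'(\ln\kappa_i')^{-\beta_*}$. Since $J_m$ is
monotone and bounded, the mean of $\mathcal{D}_i(\kappa_i')$ over the admissible $K_1$ is at most
$C\ln\ln\Lambda/\ln\Lambda$. So we can fix $K_1$ such that (b) holds with $\kappa=\kappa_i'$ for all
but $I_1(\ln\Lambda)^{-1/2}$ of the indices $i\leq I_1$. For those indices put $\kappa_i=\kappa_i'$.
For all other $i\leq I$ put $\kappa_i=K_i/C_*$. In every case
$2\Lambda\ell_i^2\leq\kappa_i^{1+\gamma^2}$. Set
\[
a_i=\frac{\kappa_i}{\Upsilon\ell_i^2},\qquad t_i=\frac{10K_i}{a_i},\qquad
\tau_i=\Lambda^{-1}+\sum_{i<i'\leq I}t_{i'} .
\]
Then $\tau_0\leq C(\ln\Lambda)^{-1-\beta_*}$. We take $\beta<\min(\beta_*,\beta_1)$, so that
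$\tau_0\leq\tau$.

\textit{Step 3: Propagation.} Fix $|\lambda|\leq2\Lambda$ and write $P=\PP-\lambda$. Put $u_0=u$ and
\[
u_i=1_{\{|P|\leq a_i/2\}}\,e^{-10K_i(P/a_i)^2}u_{i-1}.
\]
We claim that $\sup_{|s|\leq\tau_i}|e^{isP}u_i|\leq e^{-2K_{i+1}}$ on $B(x_i,4\ell_i)$, outside a
set of measure $\eps_0\ell_i^2$ in normal coordinates. By induction, or by Step 1 if $i=1$, the
same bound for $u_{i-1}$ holds on a set $S\subset B^i$ of measure $\ell_i^2$. Consider
\[
\uu(x)=\big((P/a_i)^je^{isP}u_i(x)\big)_{j\geq0,\ |s|\leq\tau_i}\in\ell^2\big(L^2(-\tau_i,\tau_i)\big).
\]
It takes values in a real space of finite dimension, $|\uu|\leq1/2$, and $|P\uu|\leq a_i|\uu|$.

The components with $j\geq2K_i$ contribute at most $4^{-K_i}$ to $|\uu|$. For $j<2K_i$,
removing the indicator function from $u_i$ makes an error at most $e^{-2K_i}$. Let
$\hat\phi$ be the Fourier transform of $\phi(\mu)=(\mu/a_i)^je^{-10K_i(\mu/a_i)^2}$. Integrating on
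the lines $\mathrm{Im}\,\mu=0,\pm a_i/2$ gives
\[
|\hat\phi(s)|\leq Ca_i\min\big(1,e^{(5K_i-a_i|s|)/2}\big).
\]
Write $\phi(P)$ as an integral of $e^{isP}$ and split the integral at $|s|=t_i$. We find that these
components are at most $CK_ie^{-2K_i}$ on $S$. Hence $|\uu|\leq e^{-K_i}$ on $S$. Theorem 2.1 gives
$|\uu|\leq e^{-4K_{i+1}}$ outside the exceptional set. The Sobolev inequality in $s$ costs a
power of $\Lambda$, and the claim follows.

By H\"older continuity, $|u_I(x_*)|\leq\Lambda^{-10}$. Now $u_I=F(\PP-\lambda)u$, where $F\geq0$ does
not depend on $\lambda$, is supported in $[-\Lambda,\Lambda]$, and is at least $1/2$ on $[-1,1]$. Since
$\int_{-2\Lambda}^{2\Lambda}F(\PP-\lambda)u\,d\lambda=u\int F$, we get $|u(x_*)|\leq C\Lambda^{-9}$.\fin

\noindent Proof of Theorem 1.1 .- It suffices to consider large $\Lambda$ and
$u\in\mathcal{X}_\Lambda$ of norm one. The entire function $F(z)=e^{-z\PP}u_{|\omega}$ has norm at most
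$e^{3\tau\Lambda}$ for $|z|\leq3\tau$. Apply the two constants theorem in this disc slit along
$[0,\tau]$. With Corollary 2.1 it gives $\sup_{[0,\tau]}\|F\|\geq e^{-C\tau\Lambda}$. As $F$ is
$\Lambda$-Lipschitz on $[0,\tau]$, \eqref{spec2} follows.

Next let $N=\lceil10\tau\Lambda\rceil$ and $\omega'\Subset\omega$, and suppose that
$\|u\|_{L^2(\omega)}\leq\Lambda^{-2N}$. By finite speed of propagation,
$\|\cos(t\sqrt\PP)u\|_{L^2(\omega')}\leq C\Lambda^{-2N}$ on a fixed interval $|t|\leq t_0\leq1$. The Taylor
polynomial of degree $6N-1$ obeys the same bound, because
$\Lambda^{3N}/(6N)!\leq\Lambda^{-2N}$. Estimating its coefficients gives
$\|\PP^ju\|_{L^2(\omega')}\leq(2j)!\,C^N\Lambda^{-2N}$ for $j\leq N$. So for $|s|\leq\tau$,
\[
\|e^{is\PP}u\|_{L^2(\omega')}\leq(CN)^N\Lambda^{-2N}+\sum_{j>N}\frac{(\tau\Lambda)^j}{j!}\leq Ce^{-N}.
\]
This contradicts Corollary 2.1 for $\omega'$. Hence $\|u\|_{L^2(\omega)}\geq\Lambda^{-2N}$, which is
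\eqref{spec1}.\fin

\subsection{Proof of Theorem 2.1}

The parameters $n,j,M,\eps,\vartheta,\gamma,\beta_0$ are fixed in this order, and then $\kappa$ is
taken large. Constants $C,c$ may depend on $\Upsilon$, $\eps_0$ and the parameters already fixed.
Constants $C_0$ depend only on $\Upsilon$. We take $N_0$ so large that the fixed discs of Sections
2.4.6 to 2.4.8, or their preimages under any map of (T2), lie in $B_{N_0/16}$. We put
\[
B_*=B_{N_0/2},\qquad r_0=\kappa^{-1/2-\gamma}.
\]

By the Runge property there are finitely many solutions of $Lw+\lambda\varrho w=0$ without
common zero in $\overline{\mathcal{O}}$. We append tiny multiples of them to $\uu$. So we may assume that
$0<|\uu|\leq1$, and that $|\uu|\leq2e^{-K}$ on a subset of $B_1$ of measure $1$. We may also assume
\begin{equation}\label{nontriv}
|\{x\in B_4:|\uu(x)|\geq e^{-K}\}|\geq\eps_0,
\end{equation}
since otherwise there is nothing to prove.

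\subsubsection{Cells}

Put $W(x,s)=\|\uu\|_{2,B(x,s)}$. If $g$ is a standard Gaussian vector and $u=g\cdot\uu$, then for
every disc $B$ and $t>0$,
\begin{equation}\label{gauss}
\Prob\big(\|u\|_{2,B}\leq t\|\uu\|_{2,B}\big)\leq2t,\qquad
\Prob\big(\|u\|_{2,B}\geq t^{-1}\|\uu\|_{2,B}\big)\leq t^2 .
\end{equation}
The first bound comes from
$\mathbb{E}\exp(-t^{-2}\sum\sigma_i^2g_i^2)\leq(1+2t^{-2})^{-1/2}$ when $\sum\sigma_i^2=1$.

\stat{Lemma 2.1}{For every $n$ there is $n'\geq2$ with the following property for large $\kappa$.
If $s\leq r_0$ and $W(x,8s)\leq8^nW(x,s)$, then $W(y,2t)\leq n'W(y,t)$ whenever
$B(y,2t)\subset B(x,s)$.}

\pf Let $B^i=B(y,7\cdot2^{-i}s)$, $i\geq0$. By \eqref{gauss} we can choose $g$ such that
\[
\|u\|_{2,B^i}\geq c2^{-i}\|\uu\|_{2,B^i},\qquad\|Lu\|_{2,B^i}\leq C2^i\|L\uu\|_{2,B^i}\qquad\text{for all }i,
\]
and such that $u$ and $\uu$ have comparable norms on the discs of center $y$ and radii
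$t,2t,2s,7s$. Take $\tilde L$ and $\Psi$ from (T2). Let $U_i$ solve $\tilde LU_i=0$ in $B^i$ with
$U_i=u$ on $\partial B^i$. By (T1),
\begin{equation}\label{repl}
|u-U_i|\leq C\kappa^{-\gamma}\|u\|_{2,B^i}\quad\text{in }B^i .
\end{equation}
Normalize $\|u\|_{2,B^0}=1$. Translate and dilate $z$ so that $\Psi(y)=0$ and $D(0,1)$ is the
largest centered disc in $\Psi(B(y,s))$. Let $\mathsf{s}(a)=\sup_{D(0,a)}|u\circ\Psi^{-1}|$.

We have $|U_0|\leq C$ on $B(y,6s)$ and $\sup_{B(y,2s)}|U_0|\geq c8^{-n}$. The three circles
inequality gives $\sup_{D(0,a)}|U_0\circ\Psi^{-1}|\geq ca^k$ for $a\leq1$, with an integer $k$
depending only on $n$ and $\Upsilon$. So if $\Gamma$ is large, and then $\kappa$ is large, the inequality
\begin{equation}\label{ind}
\mathsf{s}(\Gamma a)\leq\Gamma^{k+1/2}\mathsf{s}(a)
\end{equation}
holds for $a=1/\Gamma$. Suppose that it holds for some $a\leq1/\Gamma$. Choose $i$ with
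$D(0,c\Gamma a)\subset\Psi(B^i)\subset D(0,\Gamma a)$ and expand $U_i\circ\Psi^{-1}$ in homogeneous
harmonic polynomials. Estimate the terms of degree at most $k$ on $D(0,a/\Gamma)$ and the
others on $D(0,c\Gamma a)$. This gives
\[
\mathsf{s}(a)\leq C\Gamma^k\mathsf{s}(a/\Gamma)+C(\Gamma^{-k-1}+\Gamma^k\kappa^{-\gamma})\,\mathsf{s}(\Gamma a),
\]
with $C$ independent of $\Gamma$. The last term is at most $\mathsf{s}(a)/2$, so \eqref{ind} holds
for $a/\Gamma$. Thus $\mathsf{s}$ is doubling. By (T2), (T1) and \eqref{repl},
$\|u\|_{2,B(y,2t)}\leq C\sup_{B(y,t/4)}|u|\leq C\|u\|_{2,B(y,t)}$.\fin

We fix $n\geq2/\alpha$, larger than two constants $C_0$ met in Lemmas 2.4 and 2.8. Let $r(x)$
be the largest $s\leq r_0$ for which the conclusion of Lemma 2.1 holds in $B(x,s)$. The
function $r$ is positive and $1$-Lipschitz. Put
\[
W(x)=W(x,r(x)),\qquad\EE(x)=\kappa r(x)^2W(x).
\]
Thus $\EE$ is the size of the error caused by the coupling at scale $r$. By Lemma 2.1,
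$W(x,8s)>8^nW(x,s)$ if $r(x)<s\leq r_0$. Hence
\begin{equation}\label{growth}
W(x,s)\geq c\,(s/r(x))^nW(x)\qquad\text{for }r(x)\leq s\leq r_0 .
\end{equation}
On $B(x,r(x)/2)$ the functions $r$ and $W$ vary by bounded factors, and $|\uu|\leq CW$. By (T1)
and doubling, $\sup_B|\uu|\leq C\|\uu\|_{2,B}$ for all discs $B\subset B(x,r(x)/2)$. So $|\uu|^2$ is
an $A_\infty$ weight there:
\begin{equation}\label{Ainf}
|\{y\in B(x,r(x)/4):|\uu(y)|\leq tW(x)\}|\leq Ct^cr(x)^2 .
\end{equation}

Cover $B_{N_0-2}$ by finitely many \emph{cells} $Q=B(x_Q,c_1r_Q)$, with $r_Q=r(x_Q)$, such that
the discs $\frac15Q$ are disjoint. Put $Q^*=B(x_Q,r_Q/4)$, $W_Q=W(x_Q)$ and $\EE_Q=\EE(x_Q)$.
Two cells are neighbors if the discs $Q^*$ meet. This defines a graph of bounded degree.
Let $Q^\circ$ be $Q$ minus all the discs $B(x_{Q'},c_2r_{Q'})$, where $c_2<c_1$ is so small that
$|Q^\circ|\geq0.9|Q|$.

We now fix $c_1$. For a map $\Psi$ of (T2), let $\Psi_Q=(\Psi-\Psi(x_Q))/t_Q$, with $t_Q$ minimal
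such that $\Psi_Q(Q)\subset D(0,1)$. By the Remez inequality \cite{BG} and (T2), there is
$\Gamma_0=\Gamma_0(\Upsilon)\geq1$ such that
\begin{equation}\label{remez}
\sup_{D(0,1)}|p|\leq\Gamma_0^j\,\av{|p\circ\Psi_Q|}{S}
\end{equation}
for all polynomials $p$ of degree at most $j$, $j\geq1$, and all $S\subset Q$ with $|S|\geq|Q|/3$. We
choose $c_1=c_1(\Upsilon)\leq10^{-5}$ so that $D(0,8\Gamma_0)\subset\Psi_Q(\frac12Q^*)$ for every such map.

\subsubsection{A random combination}

In case (b) we shall need extra components. A \emph{companion} is a smooth vector function
$\mathbf{w}$, with a bounded number of nonzero components on each $Q^*$, such that
\[
|\mathbf{w}|\leq W,\qquad L\mathbf{w}+\lambda\varrho\mathbf{w}=\mathbf{f}_0+\dv\mathbf{f}_1,\qquad
r^2|\mathbf{f}_0|+r|\mathbf{f}_1|\leq\EE,
\]
each component of $\mathbf{f}_0,\mathbf{f}_1$ being supported in the support of that of $\mathbf{w}$. Until
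the end of Section 2.4.6, $\mathbf{w}$ is any companion, possibly zero. Let $g$ be a standard
Gaussian vector and
\[
u=g\cdot(\uu,\mathbf{w}),\qquad Lu+\lambda\varrho u=f=f_0+\dv f_1,\qquad f_1=g\cdot(0,\mathbf{f}_1).
\]
With the graph distance between cells, define
\[
\xi_Q=\max_{Q'}2^{-\dist(Q,Q')}\Big(1+\frac{\|u\|_{2,Q'^*}}{W_{Q'}}
+\frac{r_{Q'}^2\|f_0\|_{2,Q'^*}+r_{Q'}\|f_1\|_{\infty,Q'^*}}{\EE_{Q'}}\Big),
\]
and $\xi(x)=\max_{Q\ni x}\xi_Q$. Neighbors have comparable $\xi_Q$. The seminorms in the bracket
have bounded second moments, so $\Prob(\xi_Q>t)\leq Ce^{-ct^2}$. By (T1), the $C^\alpha$ norm of $u$
on $\frac12Q^*$, at scale $r_Q$, is at most $C\xi_QW_Q$.

Let $m_Q$ be the largest number such that $S_Q=\{x\in Q^\circ:|u|\geq m_Q\}$ has measure at
least $|Q|/2$. Then $|u|\leq m_Q$ on a subset of $Q$ of measure $0.4|Q|$.

\stat{Lemma 2.2}{We have $\Prob(m_Q\leq t\xi_Q^3W_Q)\leq Ct$. Suppose that the covariance matrix of
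$(u(x),u(y))$ has determinant at least $a^2W_Q^4$ for $(x,y)\in Q^2$ outside a set of measure
$|Q|^2/10$. Then this probability is at most $Ct^2/a$.}

\pf Let $Z$ be $u(x)$ or $(u(x),u(y))$, of dimension $k$ and covariance $\mathsf{C}$. Let $g'$ be the
projection of $g$ on the $k$-dimensional space which determines $Z$. Then
$\xi_Q(g)\leq\xi_Q(g-g')+C|g'|$. The first term has Gaussian tails and is independent of $g'$.
Hence
\[
\Prob(|Z|\leq b,\ \xi_Q\geq i)\leq Ce^{-ci^2}b^k(\det\mathsf{C})^{-1/2}.
\]
Summing over $i\geq1$ gives $\Prob(|Z|\leq b\xi_Q^3)\leq Cb^k(\det\mathsf{C})^{-1/2}$. By \eqref{Ainf}, the
variance of $u(x)$ is at least $cW_Q^2$ on nine tenths of $Q$. On the event considered,
$|u|\leq t\xi_Q^3W_Q$ on a fraction $0.4$ of $Q$, hence at both points of a fraction $0.16$ of the
pairs. We conclude by Fubini's theorem and Markov's inequality.\fin

Call $Q$ \emph{noisy} if $m_Q<M\xi_Q^3\EE_Q$ and \emph{quiet} otherwise. The centers of the
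noisy cells are the \emph{poles}. A cell is noisy with probability at most $C\kappa r_Q^2$, and
$\sum r_Q^2\leq C$. By Lemma 2.2 there is an event $\GG$ of probability greater than $0.99$ on which
\begin{equation}\label{event}
\sum_Q\min\big(1,\xi_Q^3\EE_Q/m_Q\big)^{4/3}\leq C\kappa,\qquad\xi_Q\leq\ln(1/r_Q)\ \text{ for all }Q.
\end{equation}
In particular there are at most $C\kappa$ poles. We now fix $g\in\GG$ and take $\tilde L$ and $\Psi$
from (T2).

\subsubsection{An exact scalar equation}

Let $S$ be the union of the sets $S_Q\cap B_*$ over the quiet cells.

\stat{Lemma 2.3}{If $M$ is large, there are real functions $v$ and $V$ such that $\tilde Lv=Vv$ in
$B_*$ outside the poles,
\[
|v-u|\leq C\xi\EE\Big(1+\frac{r}{\dist(\cdot,\mathrm{poles})}\Big)^C,\qquad
|V|\leq C|\lambda|+\frac{C\kappa\xi W}{|u|}1_S ,
\]
with $C$ independent of $M$. Moreover $|v-u|\leq|u|/2$ on $S$, and $V=0$ near the zeros of $v$ and
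near the poles.}

\pf \textit{Step 1: On a noisy cell $Q$, $|\lambda u|\leq\kappa W$.} Put
$a=M\xi_Q^2(|\lambda|+\kappa)r_Q^2$. On $\frac12Q^*$, $u$ is within $Ca\xi_QW_Q$ of a solution $U$ of
$\tilde LU=0$. So $|U|\leq Ca\xi_QW_Q$ on a fraction $0.4$ of $Q$. Apply \eqref{remez} to the Taylor
polynomials of $U\circ\Psi_Q^{-1}$. We get $\sup_Q|u|\leq C(\Gamma_0^ia+8^{-i})\xi_QW_Q$ for all $i$,
and hence $\sup_Q|u|\leq Ca^c\xi_QW_Q$. By \eqref{event} this is at most $\kappa^{-c\gamma}W_Q$. The
claim follows if $\gamma$ is small.

\textit{Step 2: Moving a source.} Let $F=F_0+\dv F_1$ be supported in $Q$, with
\[
[F]_Q:=r_Q^2\|F_0\|_{q,Q}+r_Q\|F_1\|_{\infty,Q}\leq1 .
\]
We work in the coordinate $z=\Psi_Q(x)$. For harmonic polynomials of degree at most $j$,
$|F(p)|\leq Cj\sup_{D(0,1)}|p|$. We choose $F'$ which acts on them as $F$ does. If $Q$ is quiet,
\eqref{remez} and the Hahn-Banach theorem give such a function $F'$ on $S_Q$, with
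$r_Q^2|F'|\leq Cj\Gamma_0^j$. If $Q$ is noisy, we take a real combination of the derivatives
$\partial_z^i,\partial_{\bar z}^i$, $i\leq j$, of the Dirac mass at $z=0$.

By its expansion at infinity, the logarithmic potential of $F-F'$ is $O(2^{-j})$ for
$|z|\geq2\Gamma_0$. Cut it off between $|z|=4\Gamma_0$ and $|z|=8\Gamma_0$. We obtain $w$ supported
in $Q^*$ with
\[
\tilde Lw=F-F'-F'',\qquad r_Q^2\|F''\|_{q,Q^*}\leq C2^{-j}.
\]
Here we used the reverse H\"older inequality for the Jacobian. By (T1), $|w|\leq C_j$ if $Q$ is
quiet, and $|w|\leq C_j(1+|z|^{-j})$ if $Q$ is noisy.

\textit{Step 3: Iteration.} Let $S^+$ be the set $\{|u|\geq M\xi\EE\}$ minus the discs
$B(x_Q,c_2r_Q)$ of the noisy cells. Write $\tilde Lu=-\lambda\varrho u1_{S^+}+F$. By Step 1, and
since $M|\lambda|r_0^2\leq1$, we have $[F]_Q\leq C\xi_Q\EE_Q$ for every cell. Split $F_0$ and $F_1$ along
a partition subordinate to the cells, and apply Step 2 in each cell which meets $B_*$. Fix
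$j$ so large that the sum of the errors $F''$ satisfies half the bound of $F$. Repeat
indefinitely, and let $v$ be $u$ minus the sum of all the functions $w$.

This gives the bound on $v-u$. Outside the poles, $\tilde Lv+\lambda\varrho u1_{S^+}$ is supported
in $S$ and bounded by $C\kappa\xi W$. On $S\cup S^+$ we have $|v-u|\leq C\xi\EE\leq|u|/2$ if $M$ is
large, and $|u|$ is bounded below. So $V=\tilde Lv/v$ has the stated properties.\fin

For a closed set $Y$ put
\[
d_Y(x)=\dist(x,Y),\qquad\delta_Y(x)=\inf\{t>0:\diam(Y\cap\overline{B}(x,t))\geq t/100\}.
\]
Then $\delta_Y\geq d_Y$. If $x\notin Y$ and $y_1\in Y$ is nearest to $x$, the definition gives
\begin{equation}\label{cluster}
Y\cap B(x,\delta_Y(x))\subset\overline{B}(y_1,d_Y(x)/99).
\end{equation}
Let $Y_0$ consist of the zeros of $v$, the poles, and the complement of $B_*$. Let $\Pi$ be a
maximal $r_0/10$-separated subset of $\{d_{Y_0}\geq r_0/10\}$. It has at most
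$C\kappa^{1+2\gamma}$ points. Put $Y=Y_0\cup\Pi$, $d=d_Y$ and $\delta=\delta_Y$. Then
$\delta\leq\min(\delta_{Y_0},r_0)$.

\stat{Lemma 2.4}{If $M$ is large, then $\delta^2|V|\leq CM^{-1/3}$, with $C$ independent of $M$.
Moreover $\int V^2\delta^2\leq C\kappa$.}

\pf For $x\in S$ put $s(x)=r(x)(|u(x)|/\EE(x))^{1/3}$. Then
\[
s\geq cM^{1/3}\xi r\ \text{ on }S,\qquad|V|\leq C|\lambda|+C\xi rs^{-3}1_S\leq C|\lambda|+CM^{-1/3}s^{-2}1_S .
\]
We claim that $\min(\delta_{Y_0},r_0)\leq s$ on $S$. This gives the first bound. It also gives the
second one by \eqref{event}, because $\lambda^2r_0^2\leq\kappa$ and
$(\xi rs^{-3})^2s^2=\xi^2r^{-2}(\EE/|u|)^{4/3}$.

Suppose that the claim fails. Among the points where it fails, take $x$ with $s=s(x)$ less
than twice the infimum. Write $r=r(x)$ and $d_0=d_{Y_0}$. By the choice of $x$,
\[
|V|\leq CM^{-1/3}\min(d_0,s)^{-2}\quad\text{everywhere.}
\]
So the Harnack inequality holds for $v$ on the discs $B(y,\min(d_0(y),s)/2)$, with a
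constant $C_0$.

We have $d_0(x)\geq c_2r/4$. Otherwise, by \eqref{cluster}, $v$ would keep a strict sign on the
boundary of $B(x,c_2r/2)$ and vanish inside. This contradicts the maximum principle, since
this disc has no pole and $r^2|V|$ is small in it.

If $d_0(x)\geq s/1000$, choose $y\in B(x,s/2000)$ with $|\uu(y)|\geq W(x,s/2000)$. Otherwise choose
$y$ with $s/16\leq|y-x|\leq s/2$ and $|\uu(y)|\geq W(x,s/2)$. This is possible because
$W(x,s/2)>W(x,s/16)$. In both cases \eqref{cluster} shows that $d_0(y)\geq s/2000$, and that $x$
and $y$ are joined by a Harnack chain of $C+C_0\ln(s/r)$ discs.

A cell $Q$ containing $y$ lies in $B(y,s/4000)$. So its center is not a pole, and $Q$ is quiet.
Take $y'\in S_Q$. Then
\[
|u(y')|\leq C(s/r)^{C_0}|u(x)|,\qquad W(y')\geq c(s/r)^nW(x),\qquad r(y')\leq2s,
\]
by the Harnack inequality and \eqref{growth}. Hence $s(y')^3\leq C(s/r)^{1+C_0-n}s^3$. If
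$n\geq C_0+2$ and $M$ is large, then $s(y')<s/4000\leq d_0(y')$. So the claim fails at $y'$, which
contradicts the choice of $x$.\fin

\subsubsection{An almost subharmonic function}

We now regard $v$ as a function of $z=\Psi(x)$. Let $\dd$ and $\rho$ be given by (T3) with
$Z=\Psi(Y)$. Note that $\rho\geq c$. Let $\nu$ and $\nu_\Pi$ be the counting measures of the images
of the poles and of $\Pi$.

\stat{Lemma 2.5}{If $M$ is large, there are a function $h$ and a vector field $E$ on $\Psi(B_*)$
such that
\begin{gather}
\Delta h\geq\dv E-C(\nu+\nu_\Pi),\qquad\int|E|^2\leq C\kappa,\label{sub}\\
c\rho|v|\leq e^h\leq C|v|/\dd\qquad\text{outside }\Psi(Y),\label{two}\\
\av{e^{ch}}{\Psi(Q)}\leq C(\xi_QW_Q/t_Q)^c\qquad\text{if }Q^*\subset B_* .\label{expint}
\end{gather}}

\pf Put $\varpi=\rho\dd$. By (T2) and (T3), $\varpi\geq c/(1+\ln(\delta/d))$. On
$D_z=D(z,\dd(z)/2)$ the functions $v$, $\rho$ and $d$ vary by bounded factors. So Lemma 2.4 gives
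\[
\mathsf{m}(z):=\int_{\Psi^{-1}(D_z)}|V|\,dx\leq CM^{-1/3}\varpi(z)^4 .
\]
Let $\tilde\dd$ be a regularized distance with $c\dd\leq\tilde\dd\leq\dd/10$, and put
$\tilde v(z)=v_{\tilde\dd(z)}(z)$. Then $\tilde v/v\approx1$. On $D_z$, $v$ is a harmonic function plus
a function of mean modulus at most $C\mathsf{m}|v|$. Mollification preserves harmonic functions.
Hence, for $i\leq2$,
\[
|\nabla^i\tilde v|\leq C|v|\dd^{-i},\qquad|\nabla^i\Delta\tilde v|\leq C\mathsf{m}|v|\dd^{-2-i}.
\]
Let $\chi$ be smooth, equal to $0$ on $(-\infty,-3]$ and to $1$ on $[-2,\infty)$. Define
\[
h'=\ln|\nabla\tilde v|,\quad h''=\ln(\rho|\tilde v|),\quad h=\max(h',h''-1),\quad
E=\chi(h'-h'')\frac{\Delta\tilde v\,\nabla\tilde v}{|\nabla\tilde v|^2}.
\]
Then \eqref{two} holds. Where $E\neq0$ we have $|\nabla\tilde v|\geq c\varpi|v|/\dd$. Therefore
\[
|E|\leq\frac{C\mathsf{m}}{\dd\varpi},\qquad|\dv E|\leq\frac{C\mathsf{m}}{(\dd\varpi)^2}\leq CM^{-1/3}\rho^2 .
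\]
The Cauchy-Schwarz inequality on each $D_z$ gives
$\int|E|^2\leq C\int V^2d^2\varpi^{-2}dx\leq C\int V^2\delta^2dx\leq C\kappa$.

In two dimensions $\Delta\ln|\nabla\tilde v|=\dv(\Delta\tilde v\,\nabla\tilde v/|\nabla\tilde v|^2)$ wherever
$\nabla\tilde v\neq0$. So $\Delta h'=\dv E$ on $\{h'-h''>-2\}$. On $\{h'-h''<-1/2\}$, for large $M$,
\[
\Delta h''=\rho^2-\frac{|\nabla\tilde v|^2}{\tilde v^2}+\frac{\Delta\tilde v}{\tilde v}\geq\frac{\rho^2}{2}\geq\dv E .
\]
Hence $\Delta h\geq\dv E$ outside $\Psi(Y)$.

Near its zeros and near the poles, $v$ is harmonic, $\tilde v=v$ and $E=0$. Also $v$ vanishes on no
open set, since it would then vanish identically, while $S\neq\emptyset$. Near a zero where
$\nabla v\neq0$, the bound $\rho\leq2/\dd$ shows that $h=\ln|\nabla v|$, which is harmonic. The other
zeros are isolated, and $h$ is bounded above near them, so they are removable. Near the image
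$z_0$ of a pole or of a point of $\Pi$, we have $h\leq(j+1)\ln(1/|z-z_0|)+O(1)$ and
$E=O(|z-z_0|^{c-1})$. So $h-\Delta^{-1}\dv E$ has there a negative point mass of size at most
$2\pi(j+1)$. This proves \eqref{sub}.

For \eqref{expint}, use the coordinate $\Psi_Q$ and normalize $\xi_QW_Q=1$. The disc $Q^*$ contains
a bounded number of poles and points of $\Pi$. Let $\phi$ be the minimum of $1$ and of the
distance to their images. Then $\phi^j|v|\leq C$, and $\phi^{j+1}\nabla v$ is bounded in
$L^2(D(0,4))$ by the Caccioppoli inequality. If $\dd(z)\geq\phi(z)/10$, then
$|v|/\dd\leq C\phi^{-j-1}$ at $z$. Otherwise $v$ has a zero at distance $\dd(z)$. As $r^2|V|$ is small,
(T1) then gives $|v(z)|/\dd(z)\leq C\|\nabla v\|_{2,D(z,2\dd(z))}$. The maximal theorem and
\eqref{two} give \eqref{expint} with a small $c$.\fin

\subsubsection{Comparison of $h$ with $\ln|\uu|$}

Let $h_E$ be the logarithmic potential of $\dv E$, and put $\hat h=h-h_E$. The local $H^1$ norm of
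$h_E$ is at most $C\kappa^{1/2}$. Recall that the mean of an $H^1$ function on a disc of radius
$t\leq1/2$ is at most $C(\ln(1/t))^{1/2}$ times its norm. By \eqref{growth}, $W\leq C(r/r_0)^n$. Also
$t_Q\geq cr_Q^{1/\alpha}$. So \eqref{event} and \eqref{expint} give
\begin{equation}\label{upper}
\int_{\Psi(B_{N_0/3})}e^{ch}\leq\kappa^C .
\end{equation}

\textit{Typical points.} Let $\Theta\leq\kappa^{\gamma/4}$ be large. Call $x$ \emph{$\Theta$-typical} if
\[
|\uu(x)|\geq W(x)/\Theta,\qquad|u(x)|\geq W(x)/\Theta^2,\qquad\xi(x)\leq\Theta,
\]
and $B(x,r(x)/2)$ has no pole. By \eqref{Ainf}, the first condition fails on a set of measure at
most $C\Theta^{-c}$. Where it holds, the others fail with probability at most $C/\Theta$. At a typical
point, the H\"older bound on $u$ and Lemma 2.3 give
\begin{equation}\label{typ}
\Theta^{-3}W(x)\leq|v|\leq\Theta^2W(x)\qquad\text{on }B(x,\Theta^{-C_0}r(x)).
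\end{equation}
If moreover $\dist(x,\Pi)\geq r_0/\Theta$, which excludes a set of measure $C\Theta^{-2}$, then
\begin{equation}\label{dtyp}
d(x)\geq\Theta^{-C_0}r(x).
\end{equation}

To each disc $B(x,s)$ we attach a \emph{witness} $x'$, independent of $g$. Take a cell containing
a point of the disc where $|\uu|\geq W(x,s)$, and let $x'$ be a fixed point of this cell with
$|\uu(x')|\geq cW(x')$. Then $W(x')\geq cW(x,s)$, and $x'\in B(x,2s)$ if $r(x)\leq s$.

We shrink $\GG$, keeping $\Prob(\GG)\geq0.99$, so that the following holds with
$\Theta=\kappa^{\gamma/4}$. For $x$ outside a set of measure $\kappa^{-c}$, both $x$ and the witness of
$B(x,\kappa^{-2/\alpha})$ are $\Theta$-typical.

\medskip
\textit{Regular points.} By \eqref{nontriv}, \eqref{two} and \eqref{typ}, $\hat h\geq-C\kappa$ on a subset
of $\Psi(B_4)$ of measure at least $c$. By \eqref{sub}, $\hat h$ is subharmonic up to the potential of a
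measure of mass $C\kappa^{1+2\gamma}$. With \eqref{upper} we deduce
\begin{equation}\label{crude}
\|\hat h\|_{W^{1,1}}+\|\Delta\hat h\|\leq C\kappa^{1+2\gamma}\qquad\text{on }\Psi(B_{N_0/4}).
\end{equation}
Put $t_*=\kappa^{-0.95}$. Given $z$, put $k=\nabla\hat h(z)$ and
$l(\zeta)=h(z)+k\cdot(\zeta-z)$. Call $z$ \emph{regular} if $D(z,2t_*)$ carries no mass of
$\nu+\nu_\Pi$ and
\begin{equation}\label{reg}
|k|\leq\kappa^{1.1},\qquad\av{|h-l|}{D(z,2t_*)}+\|E\|_{L^2(D(z,2t_*))}\leq C\kappa^{-0.4}.
\end{equation}
Apply (T4) to a cutoff of $\hat h$, and the maximal theorem to $|E|^2+|\nabla h_E|^2$, both at height
$\kappa^{1.1}$. We find that all points of $\Psi(B_{N_0/8})$ are regular, outside a set of measure
$\kappa^{-c}$.

Let $z$ be regular. On $D(z,2t_*)$, $h-l$ is a subharmonic function plus a function whose scaled
$H^1$ norm is $O(\kappa^{-0.4})$. The subharmonic part is at most $C\kappa^{-0.4}$ on $D(z,t_*)$. Hence
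\[
\av{h-l}{D(\zeta,t)}\leq\kappa^{-1/3}\ln(1/t)\qquad\text{if }D(\zeta,t)\subset D(z,t_*).
\]
Suppose that $\dd\leq t_1$ on $D(z,t_*)$, where either $\kappa^{-2}\leq t_1\leq t_*/10$ or $t_1$ is a
large constant. The second choice is always possible. By (T3),
$1/\rho\leq C\dd\,(1+\ln(t_1/\dd))$ on $D(z,t_*/2)$. Take $t=\min(\dd(\zeta),t_*)/2$ above, and use
\eqref{two} and the Harnack inequality. We obtain
\begin{equation}\label{supv}
|v|\leq Ct_1e^{l}\qquad\text{on }D(z,t_*/2).
\end{equation}
Now let $z=\Psi(x)$, let $r(x)\leq s\leq r_0$, and assume that
$t=\diam\Psi(B(x,2s))\leq t_*/2$. If $x$ and the witness of $B(x,s)$ are $\Theta$-typical, then
\eqref{growth}, \eqref{two}, \eqref{typ} and \eqref{supv} give
\begin{equation}\label{wit}
c\Big(\frac{s}{r(x)}\Big)^nW(x)\leq W(x,s)\leq C\Theta^3t_1e^{h(z)+|k|t}\leq
C\Theta^5e^{|k|t}\frac{t_1}{\dd(z)}W(x).
\end{equation}

\stat{Lemma 2.6}{There is $C_1\geq1$ such that on $B_{N_0/8}$, outside a set of measure $\kappa^{-c}$,
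\[
r\geq\kappa^{-C_1},\qquad|\uu|\geq W/\kappa,\qquad\big|h\circ\Psi-\ln|\uu|\big|\leq C\ln\kappa .
\]}

\pf Take $\Theta=\kappa^{\gamma/4}$, $s=\kappa^{-2/\alpha}$ and $t_1=C$. Then $|k|t\leq1$. By
\eqref{dtyp}, $\dd(z)\geq\kappa^{-C}r(x)^{1/\alpha}$. If $r(x)\leq s$, then \eqref{wit} gives
$r(x)^{n-1/\alpha}\geq\kappa^{-C}$. This proves the first bound. The others follow from
\eqref{two} and \eqref{typ}.\fin

Fix $\sigma=\kappa^{-2C_1/\alpha}$. By Jensen's inequality, \eqref{upper} and \eqref{expint},
\begin{equation}\label{moll}
\hat h_\sigma\leq\kappa^{0.6},\qquad\text{and}\qquad
\hat h_\sigma\leq\ln W_Q+\kappa^{0.6}\ \text{ on }D(\Psi(x_Q),3\sigma)\ \text{ if }r_Q\geq\tfrac12\kappa^{-C_1}.
\end{equation}

\subsubsection{Superharmonic majorants and proof of case (a)}

The set $\Pi$ may have many more than $K$ points. We show that its net effect is small.

Let $N\geq4$, and let $N'$ be such that $\Psi(B_N)\subset D(0,N')$ for all maps of (T2). Only two
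values of $N$ will be used, both depending only on $\Upsilon$. Put
\[
b(z)=-1+3\ln^+\frac{|z|}{8N'},\qquad h_K=\big(\max(\hat h_\sigma,Kb)\big)_\sigma .
\]
The maximum is read as $Kb$ for $|z|\geq16N'$, which is consistent by \eqref{moll}. The function
$h_K$ is smooth, it is a constant plus the potential of $\Delta h_K$, and $\int\Delta h_K=6\pi K$. By
Kato's inequality, $(\Delta h_K)^-\leq C(\nu+\nu_\Pi)_{\sigma\sigma}$. Moreover
\begin{equation}\label{neg}
\Delta h_K(z)<0\quad\Longrightarrow\quad|z|<17N'\ \text{ and }\ h_K(z)\leq1+\sup_{D(z,\sigma)}\hat h_\sigma .
\end{equation}
By \eqref{crude} and Lemma 2.6, outside a set of measure $\kappa^{-c}$,
\begin{equation}\label{close}
\big|h_K\circ\Psi-\max(\ln|\uu|,Kb\circ\Psi)\big|\leq\kappa^{0.6}.
\end{equation}

Take a square grid of mesh $\ell\leq1$. The \emph{majorant} $H$ is the least function above $h_K$
which equals $h_K$ on the grid lines and is superharmonic in each square. By the theory of the
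obstacle problem \cite{KS}, $\Delta H=\mu_+-\mu$, where $\mu_+\geq0$ lives on the grid lines and
$0\leq\mu\leq(\Delta h_K)^-$ lives on the contact set $\{H=h_K\}$. Thus
$\|\Delta H\|\leq2\|\mu\|+6\pi K$. If $H'\geq h_K$ is continuous and $\Delta H'$ is a measure, then in
each square $H$ is at most $H'$ plus the Green potential of $(\Delta H')^+$. The bounds for the Green
function of a square give
\begin{equation}\label{green}
\|(H-H')^+\|_{L^1}\leq C\ell^2\|\Delta H'\|,\qquad\|H-h_K\|_{W^{1,1}}\leq C\ell\kappa^{1+2\gamma}.
\end{equation}

\stat{Lemma 2.7}{For each $\eps>0$ there are $\vartheta,s_0>0$ with the following property. Let
$s\leq s_0$. Let $X$ be the set of contact points $z=\Psi(x)\in D(0,17N')$, at distance at least
$s^{\alpha/2}$ from the grid lines, such that
\begin{equation}\label{flatc}
\av{(h_K(z)-h_K)^+}{\Psi(B(x,s))}\leq Ks^{2-\vartheta}.
\end{equation}
Then $\mu(X)\leq\eps(K+\|\mu\|)$.}

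\pf Let $\eta\leq1/10$ be small. Put $\vartheta=\alpha\eta$, $\mathsf{M}=K+\|\mu\|$ and
$a=Ks^{2-\vartheta}$. For $z\in X$, let $D(z,t)$ be the largest centered disc in $\Psi(B(x,s))$. In it $H$
is superharmonic and $H\geq h_K$, with equality at $z$. So $\av{|H-H(z)|}{D(z,t)}\leq Ca$, and hence
$\mu(D(z,t/2))\leq Ca$.

Consider first the points with $t\leq s^{1+\eta}$. Choose a maximal $cs$-separated family among
their preimages $x$. The sets $\Psi(B(x,s))$ have total area at most $Cs^{2\eta}$. By (T2) the family
has at most $Cs^{2\alpha\eta-2}$ members. So these points carry a mass at most $CKs^{\alpha\eta}$.

Let $X'$ be the rest of $X$. Put $\varsigma=s^{1+\eta}/10$, $F=\nabla H_\varsigma$, and let $X''$ be the
$\varsigma$-neighborhood of $X'$. Then $\mu(X')\leq-\int_{X''}\dv F$. The Riesz decomposition in
$D(z,t/2)$ gives
\[
|F|\leq Ca/\varsigma\leq\mathsf{M}s^{3/4},\qquad|\dv F|\leq Ca/\varsigma^2\leq\mathsf{M}s^{-3\eta}\qquad\text{on }X''.
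\]
Take $G$ from (T4) for $H_\varsigma$. Put $\mathsf{D}=\mathsf{M}s^{-4\eta}$ and
$\Gamma=\{G\leq\mathsf{D}\}$. Then $|\Gamma^c|\leq Cs^{4\eta}$, and $F$ is $9\mathsf{D}$-Lipschitz on $\Gamma$.
Define
\[
m(z)=\inf_{y\in\Gamma}\big(|F(y)|+9\mathsf{D}|z-y|\big).
\]
On $\Gamma$ we have $m=|F|$, and $|\nabla m|\leq CG$ almost everywhere. On a Whitney square of
$\Gamma^c$ we have $|\nabla m|\leq9\mathsf{D}$, and $m$ is at least $c\mathsf{D}$ times the side. By (T4) at a
nearest point of $\Gamma$, the mean of $|F|$ on the square is then at most $C\inf m$. So, on the disc
$D(0,18N')$,
\[
\int(|\nabla m|+\mathsf{M})\frac{|F|}{m}\leq C\int\min(G,\mathsf{D})+C\mathsf{M}\leq C\mathsf{M}\big(1+\eta\ln(1/s)\big).
\]
Let $\varphi=\Phi(m+\mathsf{M}\dist(\cdot,X''))$, where $\Phi(t)$ equals $1$ for $t\leq\mathsf{M}s^{3/4}$,
equals $0$ for $t\geq\mathsf{M}s^{1/2}$, and is affine in $\ln t$ in between. Then $\varphi=1$ on
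$X''\cap\Gamma$. Its support is within $s^{1/2}$ of $X''$, so $\dv F\leq0$ there. Therefore
\[
\mu(X')\leq\int\nabla\varphi\cdot F+\mathsf{M}s^{-3\eta}|\Gamma^c|\leq
C\mathsf{M}\Big(\eta+\frac{1}{\ln(1/s)}+s^\eta\Big).
\]
Here $C$ does not depend on $\eta$. We choose $\eta$ small, and then $s_0$.\fin

Let $\eps\leq1/10$. We may decrease $\vartheta$ at will, and we take
$\gamma\leq\min(\vartheta,\alpha)/100$. Apply the lemma with $s=r_0/100$. All but
$C\kappa^{1-\gamma}$ points $y\in\Pi$ satisfy $\int_{\Psi(B(y,r_0))}|\nabla h_E|^2\leq\kappa^\gamma$. Take
such a point. On $B(y,r_0/20)$ we have $\delta\geq r_0/20$, so $|v|\approx|v(y)|$ by Lemma 2.4 and
the Harnack inequality. By \eqref{two}, the oscillation of $\hat h_\sigma$ on $\Psi(B(y,r_0/40))$ is
$o(\kappa^\gamma)$. Since $\kappa^\gamma\leq Ks^{2-\vartheta}$, \eqref{neg} shows that \eqref{flatc} holds
at every $z\in D(\Psi(y),2\sigma)$ with $\Delta h_K(z)<0$.

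If $\ell\geq\ell_1:=r_0^{\alpha/4}$, then for three quarters of the translates of the grid, the mass of
$(\Delta h_K)^-$ within $s^{\alpha/2}$ of the lines is at most $\kappa^{1-\gamma}$. For these grids,
\begin{equation}\label{mass}
\mu\leq C\nu_{\sigma\sigma}+\mu',\qquad\|\mu'\|\leq2\eps(K+\|\mu\|).
\end{equation}
In particular the majorant $H_1$ for such a grid of mesh $\ell_1$ satisfies
\begin{equation}\label{H1}
\|\mu\|\leq C\|\nu\|+4\eps K,\qquad\|\Delta H_1\|\leq C(\kappa+K),\qquad
\|H_1-h_K\|_{W^{1,1}}\leq\kappa^{1-\gamma}.
\end{equation}

\textit{Conclusion in case (a).} Take $N=4$ and $\mathbf{w}=0$. We have $\|\nu\|\leq C\kappa$, with $C$
independent of $C_*$. So for large $C_*$ the majorant $H=H_1$ satisfies
\begin{equation}\label{goal}
\|\mu\|\leq10\eps K,\qquad\|H-h_K\|_{L^1}\leq\eps K .
\end{equation}
We show that \eqref{goal} implies the conclusion of the theorem, in both cases. Subtract from $H$
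the potential of $\mu$. This gives a subharmonic function $H_0$ with
$\|H_0-h_K\|_{L^1(D(0,4N'))}\leq C_0\eps K$. On this disc $h_K\leq\kappa^{0.6}$. By \eqref{close} and
(T2), $h_K\leq-K/2$ on a subset of $D(0,N')$ of measure at least $1/C_0$. Hence there is
$\theta=\theta(\Upsilon)$ such that, for $z\in D(0,N')$,
\[
H_0(z)\leq\av{H_0}{D(z,2N')}\leq-4\theta K+C_0\eps K .
\]
So for small $\eps$ we have $h_K\leq-2\theta K$ on $D(0,N')$, outside a set of measure $C_0\eps$. By
\eqref{close} and (T2), $|\uu|\leq e^{-\theta K}$ on $B_4$ outside a set of measure
$C_0\eps^\alpha+\kappa^{-c}$. We fix $\eps$ so that this is less than $\eps_0$.\fin

\subsubsection{Flat points and exponential points}

From now on $\mathcal{D}(\kappa)\leq(\ln\kappa)^{-1/4}$. Put
\[
R=(\ln\kappa)^{\beta_0},\qquad\Theta=R^{\vartheta/6},\qquad s_i=R^i/\kappa,\qquad
\hh=\max(\ln|\uu|,-K),
\]
and assume $\kappa/\Theta\leq K\leq\kappa$. We take $\vartheta\leq\alpha$ so small that
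$\Theta^{C_0+2}\leq R$, with $C_0$ from \eqref{dtyp}. We take $\beta_0<1/50$, so that
$e^{R^{50}}=\kappa^{o(1)}$. Let $N_1$ be such that $\Psi^{-1}(D(0,18N'))\subset B_{N_1-2}$ for all maps of
(T2), where $N'$ corresponds to $N=4$.

\medskip
\textit{Correctors.} Let $C_2=C_2(\Upsilon)\geq10$ be the exponent chosen in Lemma 2.8. We claim that,
if $\beta_0$ is small, then for $x\in B_{N_1}$ outside a set of measure $C/R$ there are a constant
matrix $\bar A$ satisfying \eqref{ell} and smooth functions $\chi_i,\psi_i$ such that
\begin{equation}\label{corr}
A(e_i+\nabla\chi_i)=\bar Ae_i+\nabla^\perp\psi_i,\qquad|\chi_i|+|\psi_i|\leq s_{-C_2}\qquad\text{on }B(x,s_{40}).
\end{equation}
Choose $m$ with $2^{-m}\approx s_{42}$, and let $m'$ be the larger index in the definition of
$\mathcal{D}(\kappa)$. Then $J_{m'}-J_m\leq\mathcal{D}(\kappa)$. On each square $\Sigma$ of side $2^{-m}$ take
$\bar A=\bar A_\Sigma$. Define $\chi_i,\psi_i$, with mean zero, by $\nabla\chi_i=\nabla w_{m,i}-e_i$ and the
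identity in \eqref{corr}. By \eqref{J}, $\nabla\chi_i$ and $\nabla^\perp\psi_i$ are within
$C\mathcal{D}(\kappa)^{1/2}$ in $L^2(\mathcal{O})$ of $\nabla w_{m',i}-e_i$ and $A\nabla w_{m',i}-\bar A_{m'}e_i$.
These fields are bounded in $L^2$ and have mean zero on the squares of side $2^{-m'}$. The Ne\v{c}as
inequality $\|\chi-\av{\chi}{\Sigma}\|_{L^2(\Sigma)}\leq C\|\nabla\chi\|_{H^{-1}(\Sigma)}$ gives
\[
\|\chi_i\|_{L^2(\mathcal{O})}+\|\psi_i\|_{L^2(\mathcal{O})}\leq C2^{-m}\mathcal{D}(\kappa)^{1/2}+C2^{-m'}\leq
C2^{-m}(\ln\kappa)^{-1/8}.
\]
Discard the fraction $1/R$ of the squares where these norms are largest, and the points within
$s_{41}$ of the sides. Up to affine functions, $\chi_i$ and $\psi_i$ solve uniformly elliptic equations,
with bounded mean energy. Interpolation with their interior H\"older bounds gives
$|\chi_i|+|\psi_i|\leq2^{-m}R^C(\ln\kappa)^{-c}$. This proves the claim.

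\medskip
Call $x$ \emph{flat} if $r(x)\geq\kappa^{-C_1}$, $|\uu(x)|\geq W(x)/\kappa$ and
\[
\|\hh-\hh(x)\|_{q',B(x,2/R)}\leq\kappa\Theta^4R^{-2}.
\]
Call $x$ \emph{exponential} if \eqref{corr} holds and there is $k_0\in\mathbb{R}^2$, with
$cR^{-2}\leq|k_0|/\kappa\leq CR^2$, such that
\begin{equation}\label{expo}
r(y)\approx|k_0|^{-1},\qquad W(y)\approx W(x)e^{k_0\cdot(y-x)}\qquad\text{for }y\in B(x,s_{10}/4).
\end{equation}
These notions do not depend on $g$.

\stat{Lemma 2.8}{Outside a set of measure $C\Theta^{-c}$, each point of $B_{N_1-1}$ is flat or
exponential.}

\pf Take $\mathbf{w}=0$, $g\in\GG$ and $N=N_1$, and let $H_1$ be as in \eqref{H1}.

\textit{Step 1: A dichotomy.} By \eqref{close} and \eqref{H1},
$|H_1\circ\Psi-\hh|\leq\kappa^{1-\gamma/2}$ on $B_{N_1}$ outside a set of measure $\kappa^{-c}$. Both
functions are $O(\kappa)$ in every $L^p(B_{N_1})$, so they are within $\kappa^{1-c}$ in $L^{q'}(B_{N_1})$.
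By \eqref{crude}, the two mollifications in $h_K$ change gradients by $O(1)$ in $L^1_{loc}$. So, outside a
set of measure $\kappa^{-c}$, $\nabla H_1$ is within $\kappa^{1-\gamma/2}$ of $0$ or of $\nabla\hat h$.

We also use (T4) for $H_1$ with $p=q'^2$, and the maximal theorem for the Jacobians of $\Psi^{\pm1}$.
Altogether, for $x$ outside a set of measure $C\Theta^{-c}$, the point $z=\Psi(x)$ is regular,
$\dist(x,\Pi)\geq r_0/\Theta$, Lemma 2.6 and the two pointwise approximations above hold, and
\begin{equation}\label{dist}
|\nabla H_1(z)|+G(z)\leq\Theta\kappa,\qquad D(z,s/\Theta)\subset\Psi(B(x,s))\subset D(z,\Theta s)\quad\text{for }s\leq1 .
\end{equation}
If $|\nabla H_1(z)|\leq2\kappa/R$, then (T4) and (T2) give
$\|H_1\circ\Psi-H_1(z)\|_{q',B(x,2/R)}\leq C\kappa\Theta^3R^{-2}$, so $x$ is flat. Otherwise
$k=\nabla\hat h(z)$ satisfies $\kappa/R\leq|k|\leq R\kappa$.

Assume the second case. Assume also that \eqref{corr} holds, that $x$ and the witness of
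$B(x,4s_{40})$ are $\Theta$-typical, and that
$\|Lu\|_{2,B(x,s_{40})}\leq\Theta\|L\uu\|_{2,B(x,s_{40})}$. These extra conditions fail on a set of
pairs $(x,g)$ of measure at most $C\Theta^{-c}$. In Steps 2 and 3 we prove that
\begin{equation}\label{pure}
u(y)=\mathrm{Re}\big(ae^{\mathsf{p}\cdot(y-x)}\big)+O\big(R^{-1}|ae^{\mathsf{p}\cdot(y-x)}|\big)\qquad\text{on }B(x,s_{10}),
\end{equation}
for some $a\neq0$ and $\mathsf{p}\in\mathbb{C}^2$ with $\bar A\mathsf{p}\cdot\mathsf{p}=0$ and
$R^{-2}\leq|\mathsf{p}|/\kappa\leq R^2$.

\textit{Step 2: $u$ is an exponential in the variable $z$.} We have $\dd\leq t_1:=R/|k|$ on
$D(z,t_*)$. Indeed, suppose $\dd(\zeta)>t_1$. Then $\rho\dd\geq c/\ln\kappa$ on $D(\zeta,t_1/2)$. By
\eqref{two}, the oscillation of $h$ on this disc is at most $C\ln\ln\kappa$. But that of $l$ is $R$, and
the mean of $|h-l|$ there is at most $C\kappa^{-0.3}$ by \eqref{reg}. This is impossible.

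By \eqref{dtyp} and \eqref{dist}, $r(x)/R\leq\dd(z)\leq t_1$, so $r(x)\leq s_3$. Put
$\mathsf{w}=e^{h(z)}/|k|$. Now \eqref{wit}, with $s=4s_{40}$, gives
\begin{equation}\label{sizes}
W(x,4s_{40})\leq\kappa^{o(1)}\mathsf{w},\qquad|k|\dd(z)\geq\kappa^{-o(1)}.
\end{equation}
Let $u_1$ solve $\tilde Lu_1=0$ in $B(x,s_{40})$ with the boundary values of $u$. In this disc
$r\leq2s_{40}$ and $W\leq CW(x,4s_{40})$. By (T1), Lemma 2.3 and \eqref{sizes},
\begin{equation}\label{err}
\|u-u_1\|_{L^\infty}+\|\nabla(u-u_1)\|_{L^2}+\|u-v\|_{L^\infty}\leq\kappa^{-0.9}\mathsf{w}.
\end{equation}
Put $t=s_{40}/\Theta$. By \eqref{supv}, the harmonic function $u_1\circ\Psi^{-1}$ is at most
$CR\mathsf{w}e^{k\cdot(\zeta-z)}$ in modulus on $D(z,t)$. It is the real part of a holomorphic function
$F$ which is real at $z-tk/(2|k|)$. Integrate $F'$ from this point. We find that
\[
\Phi(\zeta)=\mathsf{w}^{-1}F(\zeta)e^{-\bar k(\zeta-z)}\quad\text{satisfies}\quad|\Phi|\leq CR\ \text{ on }D(z,t/4).
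\]

By \eqref{two}, $|v(z)|\geq c\,\dd(z)|k|\mathsf{w}$. If $\dd(z)|k|\geq1$, then $|\Phi(z)|\geq c$. Otherwise $v$ has
a zero at distance $\dd(z)$ from $z$. By \eqref{sizes} and \eqref{err}, $|F'|\geq c|k|\mathsf{w}$ somewhere in
$D(z,1/|k|)$. In both cases $|\Phi|\geq c$ somewhere in $D(z,2/|k|)$. By Cauchy's estimate, $\Phi$ varies
by at most $R^{-5}$ on $D(z,2\Theta s_{30})$. Hence
\begin{equation}\label{Fexp}
F(\zeta)=a_0e^{\bar k(\zeta-z)}\big(1+O(R^{-1})\big)\ \text{ on }\Psi(B(x,2s_{30})),\qquad|a_0|\geq c\mathsf{w}.
\end{equation}

\textit{Step 3: $u$ is an exponential in the variable $x$.} Write $F\circ\Psi=u_1+iu_2$. Then
$\tilde A\nabla u_1=\nabla^\perp u_2$. So $e:=A\nabla u_1-\nabla^\perp u_2=(A-\tilde A)\nabla(u_1-u)$ is bounded
by \eqref{err}. We use Tartar's oscillating test functions. Compute
$\int\phi A\nabla u_1\cdot(e_i+\nabla\chi_i)$ in two ways, and move the derivatives of $\chi_i$ and $\psi_i$ to
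the test function $\phi$. With norms taken on the support of $\phi$, this gives
\[
\Big|\int\phi\,(\bar A\nabla u_1-\nabla^\perp u_2)\Big|\leq
Cs_{-C_2}\|\nabla\phi\|_{L^2}\|\nabla(F\circ\Psi)\|_{L^2}+C\|\phi\|_{L^\infty}\|e\|_{L^2}\sum_i\|e_i+\nabla\chi_i\|_{L^2}.
\]
Let $\phi$ be a mollifier of radius $\varsigma=s_{-40/\alpha}$ centered in $B(x,s_{30})$. By (T2) and
\eqref{Fexp}, $F\circ\Psi$ varies by a factor $1+O(R^{-1})$ on the doubled disc. The Caccioppoli
inequality gives $\|\nabla(F\circ\Psi)\|_{L^2}\leq C|F\circ\Psi|$ and $\|e_i+\nabla\chi_i\|_{L^2}\leq C\varsigma$.
Take $C_2=80/\alpha+32$ and put
\[
F_1=\big(u_1+iu_2/\sqrt{\det\bar A}\,\big)_\varsigma .
\]
In linear coordinates where $\bar A$ is scalar, we obtain $|\bar\partial F_1|\leq C|F_1|/s_{31}$.

So on $B(x,s_{30})$ the function $\log F_1$ is within $C/R$ of a holomorphic function. It is also
within $C$ of $\log a_0+\bar k(\Psi-z)$, whose oscillation is at most $R^{32}$. By Taylor's formula, the
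holomorphic function is within $CR^{32-40}$ of an affine one on $B(x,s_{10})$. This proves
\eqref{pure}. The bounds on $|\mathsf{p}|$ follow from \eqref{dist}, by comparing oscillations on
$B(x,s_{10})$.

\textit{Step 4: Return to $\uu$.} Property \eqref{pure} is measurable in $(x,g)$. By Fubini's theorem,
it has probability at least $0.9$ for every non-flat $x$ outside a set of measure $C\Theta^{-c}$. Fix
such an $x$. By \eqref{gauss}, given ten discs, there is a $g$ for which \eqref{pure} holds and $u$ and
$\uu$ have comparable norms on each of them, with an absolute constant. On discs in $B(x,s_{10})$ of
radius at least $1/(2|\mathsf{p}|)$, \eqref{pure} shows that $u$ and $ae^{\mathsf{p}\cdot(y-x)}$ have
comparable $L^2$ norms, with a constant $C_0$.

Put $s=s_{10}/2$, and define $k_0$ by $e^{sk_0\cdot e_i}=W(x+se_i,s)/W(x,s)$. If these three discs are
among the ten, then $|\mathrm{Re}\,\mathsf{p}-k_0|\leq C_0/s$. Adding two more discs, we find
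\[
C_0^{-1}\leq\frac{W(y,i/|k_0|)}{e^{k_0\cdot(y-x)}W(x,1/|k_0|)}\leq C_0\qquad\text{for }y\in B(x,s),\ i\in\{1,8\}.
\]
If $8^n\geq C_0^2$, Lemma 2.1 gives $r(y)\geq1/|k_0|$. Inside $B(y,r(y)/2)$, doubling allows only
polynomial growth of $W(\cdot,1/|k_0|)$. So $r(y)\leq C/|k_0|$ on $B(x,s/2)$. This proves
\eqref{expo}.\fin

\subsubsection{Proof of case (b)}

\textit{Step 1: A companion.} Tile the plane by squares $\Sigma$ of side $s_{10}/10$. For each square
which contains an exponential point $x$, choose $\mathsf{p}$ with $\mathrm{Re}\,\mathsf{p}=k_0$ and
$\bar A\mathsf{p}\cdot\mathsf{p}=0$. Let $\eta_\Sigma\in C_c^\infty(\Sigma)$ be a standard cutoff, equal to $1$ at
distance at least $s_9$ from $\partial\Sigma$. Put
\[
\phi=R\,\EE(x)\,\eta_\Sigma\,e^{\mathsf{p}\cdot(y-x)},\qquad w_\Sigma=\phi+\sum_i\chi_i\partial_i\phi .
\]
By \eqref{corr},
\[
Lw_\Sigma=\dv(\bar A\nabla\phi)+\dv\sum_i\big(\chi_iA\nabla\partial_i\phi-\psi_i\nabla^\perp\partial_i\phi\big).
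\]
By \eqref{expo}, on $\Sigma$ we have $cs_{-2}\leq r\leq Cs_2$ and $|\nabla^i\phi|\leq CR\,\EE r^{-i}$. The first term
involves a derivative of $\eta_\Sigma$, so it is at most $CR\,\EE/(rs_9)=o(\EE/r^2)$. The field in the second
term is at most $Cs_{-C_2}R\,\EE/r^2=o(\EE/r)$. Also $|\lambda w_\Sigma|=o(\EE/r^2)$ and $|w_\Sigma|=o(W)$. So
the real and imaginary parts of the functions $w_\Sigma$ form a companion $\mathbf{w}$.

\textit{Step 2: Fewer poles.} Let $Q$ be a cell on which some $\eta_\Sigma$ equals $1$. For nine tenths
of the pairs $(y_1,y_2)\in Q^2$ we have
\[
|\uu(y_1)|\geq cW_Q,\qquad|\sin(\mathrm{Im}\,\mathsf{p}\cdot(y_1-y_2))|\geq c .
\]
Consider the covariance matrix of $(u(y_1),u(y_2))$ for such a pair. Its largest eigenvalue is at
least $cW_Q^2$, because of $\uu$. Its smallest eigenvalue is at least $c(R\EE_Q)^2$, because of
$w_\Sigma$. Lemma 2.2, with $a=cR\kappa r_Q^2$, shows that $Q$ is noisy with probability at most
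$C\kappa r_Q^2/R$.

Consider the other cells which meet $B_{N_1-2}$ and contain no flat point. Each of their points is
in the exceptional set of Lemma 2.8, or within $2s_9$ of a side of the tiling. So their total area is
at most $C\Theta^{-c_3}$, for some $c_3\in(0,1)$. We can therefore choose $g\in\GG$ such that at most
$C\kappa\Theta^{-c_3}$ poles in $B_{N_1-2}$ are centers of cells without flat points. We define $\beta_*$ by
\[
K=\kappa(\ln\kappa)^{-\beta_*}=\kappa\Theta^{-c_3/2}.
\]
The number of these poles is then $o(K)$.

\textit{Step 3: The remaining poles.} Construct $h_K$ for this $g$, with $N=4$. Let $Q$ be a noisy cell
containing a flat point $x$, and let $z\in D(\Psi(x_Q),2\sigma)$ satisfy $\Delta h_K(z)<0$. By \eqref{neg}
and \eqref{moll}, $h_K(z)\leq\hh(x)+2\kappa^{0.6}$. By \eqref{close}, $h_K\circ\Psi\geq\hh-\kappa^{0.6}$
outside a set of measure $\kappa^{-c}$, and $h_K\geq-K$ everywhere. Flatness and (T2) give
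\[
\av{(h_K(z)-h_K)^+}{\Psi(B(\Psi^{-1}(z),1/R))}\leq C\kappa\Theta^4R^{-2}\leq KR^{-2+\vartheta}.
\]
This is \eqref{flatc} with $s=1/R$.

Take a grid of mesh $\ell_2=R^{-\alpha/4}$. Translate it so that \eqref{mass} holds and at most
$C\kappa R^{-\alpha/4}=o(K)$ points of $\nu$ lie within $2R^{-\alpha/2}$ of its lines. Let $H$ be its
majorant. By \eqref{mass}, Step 2 and Lemma 2.7 with $s=1/R$,
\[
\|\mu\|\leq3\eps(K+\|\mu\|)+o(K).
\]
Finally, apply \eqref{green} with $H'$ equal to the function $H_1$ of \eqref{H1}. This gives
\[
\|H-h_K\|_{L^1}\leq\kappa^{1-\gamma}+C\ell_2^2\kappa=o(K).
\]
So \eqref{goal} holds, and Theorem 2.1 is proved.\fin

\section{Applications of the spectral inequality}

\subsection{Null controllability}

\noindent Proof of Theorem 1.2 .- We follow \cite{LR}. Put $\Lambda_m=2^m$,
$\tau_m=(\ln\Lambda_m)^{-1-\beta}$ and $a_m=\tau_m\Lambda_m$. Note that $a_{m+1}\leq2a_m$.

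By duality, \eqref{spec2} gives a constant $C'$ with the following property for large $m$. For
every initial state $y$ there is a control on $\omega\times(0,\tau_m)$ which leads to a state orthogonal
to $\mathcal{X}_{\Lambda_m}$, and both the control and this state have norm at most $e^{C'a_m}\|y\|$. Let
the solution then evolve freely during a time $4C'\tau_m$. Its norm becomes at most
$e^{-3C'a_m}\|y\|$.

We perform these steps for $m=m_0,m_0+1,\dots$ Their total duration is
\[
(1+4C')\sum_{m\geq m_0}\tau_m\leq Cm_0^{-\beta}.
\]
We may assume $T\leq1$. Then this is at most $T$ for some $m_0\leq CT^{-1/\beta}$. The state tends to
zero. For $m\geq m_0$, the control of step $m+1$ has norm at most
$e^{C'a_{m+1}-3C'a_m}\|y^0\|\leq e^{-C'a_m}\|y^0\|$. So the whole control has norm at most
$Ce^{C'a_{m_0}}\|y^0\|\leq\exp\exp(CT^{-1/\beta})\|y^0\|$.\fin

The control of each step can be chosen linear in the state at the beginning of that step. So
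the construction is also a finite time stabilization by sampled feedback, in the spirit of
\cite{BP}.

\subsection{A degenerate equation}

\noindent Proof of Theorem 1.3 .- The map $x'=|x|^{-a/2}x$ sends the unit disc onto itself. The
singular values of its differential are $|x|^{-a/2}$ and $(1-a/2)|x|^{-a/2}$. So it carries
$|x|^{-a}dx$ to a constant multiple of $dx'$. It preserves $H^1_0$, and it carries
$\int A\nabla y\cdot\nabla y\,dx$ to a Dirichlet form with a measurable, uniformly elliptic matrix.
Theorem 1.2 applies to the new equation.\fin

\end{document}
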